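\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sV}{\mathscr{V}}
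\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Ai}{\mathrm{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Determination of a domain by its Stark curve]{On the determination of a domain by its ground state energy in an electric field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the lowest Dirichlet eigenvalue of the Stark Hamiltonian as a function of the strength of an electric field of fixed direction. We prove that this single function determines every simply connected analytic planar domain, for all but finitely many directions of the field. In any dimension, it determines almost every analytic domain with a non-degenerate leftmost point. No symmetry is assumed. On the way we show that, for almost every such domain, all the eigenvalues are analytic continuations of the lowest one.
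\end{abstract}

\maketitle

\section{Introduction}

\subsection{Physical motivation}
An electron confined to a quantum wire or a quantum dot and exposed to a uniform electric field is described, in suitable units, by
\[H_F=-\Delta+Fx\quad\text{on }L^2(\Omega),\]
with Dirichlet boundary conditions. Here $\Omega\subset\R\times\R^n$ is a bounded domain with points $(x,y)$. For a wire $n=1$, and for a dot $n=2$. We denote the eigenvalues by $E_1(F)<E_2(F)\le\dots$. For $F=h^{-2}$ we also use the operator $\sL_h=h^2H_F=-h^2\Delta+x$ and its eigenvalues $\lambda_j(h)$.

A strong field presses the particle against the leftmost part of the boundary. Suppose that $x$ attains its minimum $x_{\min}$ on $\overline\Omega$ at a single point, near which $\partial\Omega$ is smooth with positive principal curvatures $\kappa_i$. Then, for fixed $j$ and $h\to0$,
\begin{equation}\label{eq.three}
\lambda_j(h)=x_{\min}+z_1h^{2/3}+\mathfrak e_jh+o(h).
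\end{equation}
Here $-z_1>-z_2>\dots$ are the zeros of the Airy function, and $\mathfrak e_j$ is the $j$-th smallest of the numbers $\sum_i(2\alpha_i+1)\sqrt{\kappa_i/2}$, $\alpha\in\N^n=\{0,1,\dots\}^n$. This was proved by Cornean, Krej\v{c}i\v{r}\'{\i}k, Pedersen, Raymond and Stockmeyer \cite{CKPRS} for $n=1$, and by Fahs \cite{Fahs}, with further terms, for all $n$. Read \cite{Read} counted the low-lying states.

The authors of \cite{CKPRS} went on to propose this effect as a probe of the geometry of nanostructures \cite{PCKRS}. Formula \eqref{eq.three} gives the position and the curvature of the boundary at one point, and turning the field gives the convex hull. We ask how much can be learned from \emph{one} direction and \emph{one} energy level: does the function $F\mapsto E_1(F)$ determine $\Omega$?

This is a relative of Kac's question \cite{Kac}, which has a negative answer for polygons \cite{GWW}. The positive results of Zelditch \cite{Zel} and Hezari--Zelditch \cite{HZ} for analytic domains use the whole spectrum of $H_0$ and assume reflection symmetries. Closer to our setting is the recovery of the Taylor series of a potential well from all the low-lying eigenvalues of $-h^2\Delta+V$. Colin de Verdi\`ere and Guillemin \cite{CdVG} did this in dimension one when the cubic term does not vanish. In higher dimensions it was done under symmetry assumptions by Guillemin--Uribe \cite{GU} and Hezari \cite{Hez}. The recent papers \cite{Wang,Wei} treat two-dimensional wells with one reflection symmetry. The use of a single eigenvalue as a function of a coupling constant was proposed by Hall \cite{Hall} for one-dimensional and radial potentials.

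We work mostly with the following class, which contains all bounded analytic domains with positive principal curvatures.

\begin{assumption}\label{ass}
The domain $\Omega$ is bounded, and $\partial\Omega$ is a connected real-analytic hypersurface. The function $x$ attains its minimum on $\overline\Omega$ at a unique point $A_0$, and the principal curvatures at $A_0$ are positive.
\end{assumption}

\subsection{Main results}
Two domains are \emph{equivalent} if one is mapped onto the other by $(x,y)\mapsto(x,Ry+c)$ with $R\in O(n)$ and $c\in\R^n$. Equivalent domains have the same eigenvalues. Two domains have the \emph{same Stark curve} if their ground state energies agree on a set of real $F$ with a finite accumulation point. Since $E_1$ is analytic, they then agree on $\R$.

\begin{theorem}\label{thm.plane}
Let $\Omega$ and $\widetilde\Omega$ be planar domains bounded by analytic Jordan curves. Suppose that the curvature of $\partial\Omega$ does not vanish at any point where $x$ is minimal. If $\Omega$ and $\widetilde\Omega$ have the same Stark curve, then they are equivalent.
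\end{theorem}

For a given $\Omega$, the hypothesis excludes only finitely many directions of the field.

In higher dimensions we need a notion of almost every domain. Let $\Omega_0$ satisfy Assumption \ref{ass}, with $A_0=0$ and with the $y_i$-axes along principal directions at $A_0$. For $\eta>0$ put
\begin{equation}\label{eq.family}
\Omega_a=\{(x+q_a(x,y),y):(x,y)\in\Omega_0\},\qquad q_a=\sum a_{m,\beta}\,\eta^{m+|\beta|}x^my^\beta.
\end{equation}
The sum runs over all monomials except $1$, $y_i$ and $y_iy_l$ with $i\ne l$. The $a_{m,\beta}$ are independent and uniformly distributed in $[-1,1]$. On $\overline\Omega_0$ we have $|q_a|\le C\eta x$. So, for small $\eta$, every $\Omega_a$ satisfies Assumption \ref{ass} with $A_0=0$. We fix such an $\eta$.

\begin{theorem}\label{thm.main}
Let $n\ge1$. For almost every $a$, any domain that satisfies Assumption \ref{ass} and has the same Stark curve as $\Omega_a$ is equivalent to $\Omega_a$.
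\end{theorem}

Theorem \ref{thm.plane} follows from the expansion of $\lambda_1(h)$ in powers of $h^{1/3}$. For $n\ge2$ this expansion supplies only a few numbers at each order, and we need the excited states. We reach them by analytic continuation. For complex $F$ the operator $H_F$ still has compact resolvent, and
\[\cZ=\{(F,E)\in\C^2: E\in\mathrm{sp}(H_F)\}\]
is an analytic curve, the \emph{spectral curve} of $\Omega$.

\begin{theorem}\label{thm.irr}
For almost every $a$, the spectral curve of $\Omega_a$ is irreducible. In particular, every $E_j(F)$ is an analytic continuation of $E_1(F)$.
\end{theorem}

\begin{remark}
Let us comment on the scope of these results.
\begin{enumerate}[\rm i.]
\item Weak fields suffice. The Taylor coefficients of $E_1$ at $F=0$, that is, the energy, the dipole moment and the polarizabilities of all orders, determine the domain.
\item The competing domain is never assumed to be generic or close to the given one.
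\item Some hypothesis is needed for $n\ge2$. The cylinders $(0,1)\times D$ over the two drums of \cite{GWW} are isospectral for every $F$. We do not know whether Theorem \ref{thm.main} holds for every domain satisfying Assumption \ref{ass}.
\end{enumerate}
\end{remark}

\begin{remark}
That all the levels are branches of one analytic function was discovered by Bender and Wu \cite{BW} for the quartic oscillator, in each parity class, and proved by Eremenko and Gabrielov \cite{EG}. For imaginary $F$, branch points of $\cZ$ were studied in \cite{MG}. For the analogous question on Bloch varieties, see \cite{Liu}.
\end{remark}

In Section \ref{sec.formal} we construct a formal series in two variables that describes the lowest level above each threshold $z_kh^{2/3}$. Section \ref{sec.plane} proves Theorem \ref{thm.plane}. For $k\ge2$ these levels are hidden among many others, and Section \ref{sec.complex} isolates them by taking $h$ complex. Section \ref{sec.irr} proves Theorem \ref{thm.irr}. In the last section we sum the series in one variable and read the boundary off the residues of the sum.

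\section{Rescaled operator and formal series}\label{sec.formal}
We place $A_0$ at the origin and rotate the $y$-axes so that, near $0$, the domain is $\{x>f(y)\}$ with
\[f(y)=\sum_i\omega_i^2y_i^2+\sum_{|\beta|\ge3}f_\beta y^\beta,\qquad\omega_i=\sqrt{\kappa_i/2}.\]
Two compact connected analytic hypersurfaces that share an open piece coincide. Hence the Taylor series of $f$ determines $\Omega$.

Put $\epsilon=h^{1/2}$ and $\mu=h^{1/3}$, and introduce the variables $x=f(y)+h^{2/3}\tau$, $y=\epsilon\sigma$. Let
\[g(\sigma)=\epsilon^{-2}f(\epsilon\sigma)=\sum_i\omega_i^2\sigma_i^2+W,\qquad W=\sum_{|\beta|\ge3}\epsilon^{|\beta|-2}f_\beta\sigma^\beta.\]
With $D=-\ii\partial$, the operator $h^{-2/3}\sL_h$ becomes, near $A_0$,
\begin{equation}\label{eq.P}
\sP=D_\tau^2+\tau+\mu\big((D_\sigma-\mu\nabla g\,D_\tau)^2+g\big)=\sA+\mu\sH+\sQ.
\end{equation}
Here $\sA=D_\tau^2+\tau$ is the Dirichlet Airy operator on $\R_+$, with eigenvalues $z_k$ and real normalized eigenfunctions $\fa_k$. The operator $\sH=K+\sum\omega_i^2\sigma_i^2$, where $K=-\Delta_\sigma$, has the Hermite eigenfunctions $\phi_\alpha$. Its lowest eigenvalue is $\varpi=\sum\omega_i$. We write $\sV=\C[\sigma]\phi_0$.

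Let $b(S)=S-\frac T6S^3+\dots\in\Q[S][[T,\epsilon^2]]$ be the formal solution of
\begin{equation}\label{eq.b}
b''=(\epsilon^2S-T)b,\qquad b(0)=0,\quad b'(0)=1.
\end{equation}
For $\cE\in\C[[T,\epsilon]]$ and $v\in\sV[[T,\epsilon]]$, the series $u(X,\sigma)=b(X-\cE+K)v$ satisfies
\begin{equation}\label{eq.pde}
\partial_X^2u+\epsilon^2\Delta_\sigma u=(\epsilon^2(X-\cE)-T)u.
\end{equation}
This is the equation $\sL_hu=(T+h\cE)u$ in the variable $X=x/h$. We impose the boundary condition
\begin{equation}\label{eq.bc}
u(g(\sigma),\sigma)=0.
\end{equation}
We give $f_\beta$ the \emph{weight} $|\beta|-2$. The weight of a product is the sum of the weights of its factors.

\begin{proposition}\label{prop.formal}
There is a unique series
\[\cE(T,\epsilon)=\sum_{m,w\ge0}\cE_{m,w}T^m\epsilon^w=\sum_{w\ge0}\cE_w(T)\epsilon^w,\qquad\cE_{0,0}=\varpi,\]
for which \eqref{eq.bc} has a solution $v$ with constant term $\phi_0$. It is even in $\epsilon$. Each $\cE_{m,w}$ is a polynomial in the $f_\beta$ whose monomials have even weight at most $w$. The monomials of weight exactly $w$ are unchanged if the term $\epsilon^2S$ is removed from \eqref{eq.b}.
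\end{proposition}

\begin{proof}
At $T=\epsilon=0$, condition \eqref{eq.bc} reads $(\sH-\varpi)\phi_0=0$. At each higher order it reads $(\sH-\varpi)v_{m,w}=\cE_{m,w}\phi_0+{}$known terms in $\sV$. This determines $\cE_{m,w}$, and $v_{m,w}$ up to a multiple of $\phi_0$, which only changes the normalization of $v$. The problem is invariant under $(\sigma,\epsilon)\mapsto(-\sigma,-\epsilon)$. Finally, $\epsilon$ enters only through the products $\epsilon^{|\beta|-2}f_\beta$ and through the term $\epsilon^2S$.
\end{proof}

\begin{proposition}\label{prop.quasi}
Let $k,N\ge1$, and let $\ell(\mu)$ be a sufficiently long partial sum of $z_k+\mu\cE(z_k\mu^2,\mu^{3/2})$. There is a function $\psi=\fa_k\otimes\phi_0+o(1)$, vanishing at $\tau=0$ and supported in a small fixed neighborhood of $A_0$, such that $\|(\sP-\ell)\psi\|=\sO(|\mu|^N)$. This also holds when $h\to0$ along a complex ray, with $\tau$ and $\sigma$ kept real.
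\end{proposition}

\begin{proof}
For $T=z_k\mu^2$ and $\epsilon^2=\mu^3$ we have $b(S)=\Ai(\mu S-z_k)/(\mu\Ai'(-z_k))$. Expand
\[\Psi(\tau,X,\sigma)=\Ai\big(\tau-z_k+\mu(X-\cE+K)\big)v\]
in powers of $\mu^{1/2}$, and let $U=\Psi|_{X=g(\sigma)}$. The coefficients of $U$ are Schwartz functions, and they vanish at $\tau=0$ by \eqref{eq.bc}. Since $\partial_X\Psi=\mu\partial_\tau\Psi$, we get
\[\sP U=\big[(D_\tau^2+\tau+\mu(K+X))\Psi\big]_{X=g}=(z_k+\mu\cE)U.\]
It remains to truncate the series, normalize and cut off.
\end{proof}

Together with \eqref{eq.three} and the spectral theorem, this gives, for real $h$,
\begin{equation}\label{eq.full}
\lambda_1(h)\sim z_1h^{2/3}+h\,\cE(z_1h^{2/3},h^{1/2}).
\end{equation}
Only the hypotheses of \eqref{eq.three} are needed for \eqref{eq.full}.

\section{The planar case}\label{sec.plane}
In this section $n=1$.

\begin{proposition}\label{prop.plane}
The series \eqref{eq.full} determines the Taylor series of $f$ up to the reflection $y\mapsto-y$.
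\end{proposition}

\begin{proof}
Suppose that $f$ and $\tilde f$ give the same series. Then $\omega=\tilde\omega$, and after a dilation we may assume that $\omega=1$. A monomial of even weight is a product of factors $f_{2r}$ and $f_lf_m$ with $l,m$ odd. If all these factors agree for $f$ and $\tilde f$, we are done. Otherwise let $w$ be the smallest weight at which one of them differs.

Then $\cE_{m,w'}=\tilde\cE_{m,w'}$ for all $m$ and all $w'<w$. The coefficients of $h^{w/2}$ and $h^{w/2+2/3}$ in $\cE(z_1h^{2/3},h^{1/2})$ are
\[\cE_{0,w}+z_1^3\cE_{3,w-4}+\dots\quad\text{and}\quad z_1\cE_{1,w}+z_1^4\cE_{4,w-4}+\dots\]
Hence
\begin{equation}\label{eq.two}
\cE_{0,w}=\tilde\cE_{0,w},\qquad\cE_{1,w}=\tilde\cE_{1,w}.
\end{equation}
Only the monomials $f_{w+2}$ and $f_lf_m$, with $l,m$ odd and $l+m=w+4$, can contribute to the differences of the two sides. So we may compute with $b=S-\frac T6S^3+\sO(T^2)$.

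At order $T^0$ we find the formal ground state energy $\mathcal G$ of $K+g$. Denote the mean in this state by $\langle\cdot\rangle$, and put $V=g-\mathcal G$. Since $K+V$ annihilates the state, the term of order $T$ in $\cE$ is
\[-\tfrac16\langle V^3+3V^2K+3VK^2+K^3\rangle=\tfrac13\langle V(K+V)V\rangle=\tfrac13\langle g'^2\rangle.\]
The virial identity $\langle\sigma g'\rangle=2(\mathcal G-\langle g\rangle)$ gives $4\langle\sigma^2\rangle=2\mathcal G-\langle2W+\sigma W'\rangle$. With the Feynman--Hellmann formula we obtain
\begin{equation}\label{eq.J}
\langle g'^2\rangle=2\mathcal G+\sum_{m\ge3}(3m-2)f_m\frac{\partial\mathcal G}{\partial f_m}+\langle W'^2\rangle.
\end{equation}

Write $\sigma^l\phi_0=\sum_rc_{lr}\phi_r$. With the usual signs of the Hermite functions, $c_{lr}\ge0$, and $c_{l3}>0$ for odd $l\ge3$. The terms of $\mathcal G$ that are linear and quadratic in $W$ are
\[\sum_m\epsilon^{m-2}f_mc_{m0}-\sum_{l,m}\epsilon^{l+m-4}f_lf_m\sum_{r\ge1}\frac{c_{lr}c_{mr}}{2r}.\]
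The quadratic terms of $\langle W'^2\rangle$ are $\sum_{l,m}\epsilon^{l+m-4}f_lf_m\sum_r2r\,c_{lr}c_{mr}$.

Let $l_0$ and $m_0$ be the first odd indices with $\tilde f_{l_0}\ne f_{l_0}$ and $\tilde f_{m_0}\ne-f_{m_0}$, with the value $\infty$ if there is none. We have
\[2(\tilde f_l\tilde f_m-f_lf_m)=(\tilde f_l-f_l)(\tilde f_m+f_m)+(\tilde f_l+f_l)(\tilde f_m-f_m).\]
For odd $l,m$, this vanishes if $l+m<l_0+m_0$, and it does not vanish for $(l,m)=(l_0,m_0)$. Thus $l_0+m_0\ge w+4$. Put $c=(\tilde f_{l_0}-f_{l_0})(\tilde f_{m_0}+f_{m_0})$ if equality holds, and $c=0$ otherwise. Put $\delta=(\tilde f_{w+2}-f_{w+2})c_{w+2,0}$. By the choice of $w$, $(\delta,c)\ne(0,0)$.

If $c=0$, the first equation in \eqref{eq.two} gives $\delta=0$, which is impossible. If $c\ne0$, let $\pi_r=c_{l_0r}c_{m_0r}$. By \eqref{eq.J}, the equations \eqref{eq.two} read
\[\delta=c\sum_{r\ge1}\frac{\pi_r}{2r},\qquad(3w+6)\delta-(3w+10)c\sum_{r\ge1}\frac{\pi_r}{2r}+c\sum_{r\ge1}2r\pi_r=0.\]
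Therefore $\sum_{r\ge1}(r-1/r)\pi_r=0$. This is impossible too, because $\pi_r\ge0$ and $\pi_3>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.plane}]
Both domains have finitely many leftmost points, and they have the same $x_{\min}=\lim_{h\to0}\lambda_1(h)$. We take $x_{\min}=0$.

For small $\delta>0$, the set $\Omega\cap\{x<\delta\}$ is a disjoint union of domains $\Omega_A$, one for each leftmost point $A$. The Agmon estimate of \cite[Proposition 2.1]{CKPRS}, whose proof uses no geometric hypothesis, shows that the ground state and its gradient are exponentially small in $\{x\ge\delta/2\}$. By the min-max principle,
\begin{equation}\label{eq.min}
\lambda_1(h;\Omega)=\min_A\lambda_1(h;\Omega_A)+\sO(h^\infty).
\end{equation}
In particular, $h^{-1}(\lambda_1-z_1h^{2/3})$ has a positive limit.

Suppose that the curvature of $\partial\widetilde\Omega$ vanished at a leftmost point. Then $\widetilde\Omega$ would contain domains satisfying the hypotheses of \eqref{eq.three} with $x_{\min}=0$ and arbitrarily small curvature. By domain monotonicity, the limit above could not be positive. So \eqref{eq.min} holds for $\widetilde\Omega$ as well.

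Along some sequence $h\to0$, the two minima are attained at fixed points $A$ and $\tilde A$. The series \eqref{eq.full} at these points are then equal. By Proposition \ref{prop.plane}, the two boundaries share an arc after an equivalence, and so they coincide.
\end{proof}

\section{Localization and complex fields}\label{sec.complex}
From now on $n\ge1$ and $\Omega$ satisfies Assumption \ref{ass}. We let $h\to0$ along a ray $\arg h=\varphi$, where $\varphi\ge0$ is small and fixed. Complex scaling at $A_0$ was used for the lowest threshold in \cite{HKR}.

\subsection{Analytic distortion}
Let $r=x-f(y)$, and let $\chi$ be a cutoff function with small support that equals $1$ near $A_0$. For small $\theta\in\R^2$, the map $(r,y)\mapsto(e^{\theta_1\chi}r,e^{\theta_2\chi}y)$ extends by the identity to a diffeomorphism of $\overline\Omega$. It transforms $\sL_h$ into
\[\sL_{h,\theta}=-h^2J^{-1}\operatorname{div}(JG\nabla)+x_\theta,\]
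where $G$ is a symmetric matrix. Since $f$ is analytic, the coefficients are holomorphic for small $\theta\in\C^2$. They satisfy $J=1+\sO(\theta)$, $G=1+\sO(\theta)$ and $x_\theta=x(1+\sO(\theta))$. For small $\theta$ and $\varphi$ we thus have
\begin{equation}\label{eq.coer}
\Re\int_\Omega(\sL_{h,\theta}u)\,\bar u\,J\ge\frac12\int_\Omega\big(|h|^2|\nabla u|^2+x|u|^2\big),\qquad u\in H^2\cap H_0^1.
\end{equation}
For integers $p>n+1$, the trace of $(\sL_{h,\theta}+1)^{-p}$ is holomorphic in $\theta$ and constant for real $\theta$. By Lidskii's theorem these traces determine the spectrum. So $\sL_{h,\theta}$ and $\sL_h$ have the same spectrum.

We fix $\theta=(2\ii\varphi/3,\ii\varphi/2)$ and write $\sL_h^\varphi=\sL_{h,\theta}$. In the real variables $\tau=r/|h|^{2/3}$ and $\sigma=y/|h|^{1/2}$, the operator $h^{-2/3}\sL_h^\varphi$ equals $\sP$ near $A_0$, with complex $\mu$ and $\epsilon$. We identify functions supported near $A_0$ with functions of $(\tau,\sigma)$, preserving the $L^2$ norm.

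\begin{lemma}\label{lem.loc}
Let $\|u\|=1$, $\lambda=\sO(|h|^{2/3})$ and $\|(\sL_h^\varphi-\lambda)u\|=o(h)$. Let $u^\flat=\chi_0(x/|h|^{1/2})u$, where $\chi_0$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Then
\[\|u-u^\flat\|=o(1),\qquad\|(\sP-h^{-2/3}\lambda)u^\flat\|=o(\mu).\]
Moreover, for all $\psi\in\mathrm{Dom}(\sA+\sH)$,
\begin{equation}\label{eq.Q}
\|\sQ\psi\|_{L^2(\{x\le2|h|^{1/2}\})}\le C|\mu|^{5/4}\|(\sA+\sH)\psi\|.
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta$ be a smooth function of $x/|h|^{1/2}$ that vanishes near $0$ and is constant near infinity. Test the equation against $\zeta^2\bar uJ$. As in \eqref{eq.coer}, we get
\[|h|^2\|\zeta\nabla u\|^2+|h|^{1/2}\|\zeta u\|^2\le o(|h|^{3/2})+C|h|\,\|u\|^2_{L^2(\operatorname{supp}\zeta)}.\]
Use this twice, with nested cutoffs. In $\{x\ge|h|^{1/2}\}$ it gives $\|u\|=\sO(|h|^{1/2})$ and $\|\nabla u\|=\sO(|h|^{-1/4})$. So the commutator of $\sL_h^\varphi$ with the cutoff, applied to $u$, is $\sO(|h|^{5/4})$. This proves the first two claims.

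Next,
\[\mu^{-1}\sQ=W-2\mu\nabla g\cdot D_\sigma D_\tau+\ii\mu\Delta g\,D_\tau+(\mu\nabla g)^2D_\tau^2.\]
In $\{x\le2|h|^{1/2}\}$ we have $|y|\le C|h|^{1/4}$. Hence $|W|\le C|h|^{1/4}|\sigma|^2$, $|\mu\nabla g|\le C|\mu|^{1/4}$ and $|\Delta g|\le C$ there. The operators $|\sigma|^2$, $D_\sigma D_\tau$, $D_\tau$ and $D_\tau^2$ are bounded relative to $\sA+\sH$.
\end{proof}

\subsection{The higher thresholds}

\begin{proposition}\label{prop.complex}
Let $\varphi>0$ be small and let $k\ge1$. As $h\to0$ with $\arg h=\varphi$, the operator $\sL_h$ has an eigenvalue $z_kh^{2/3}+h(\varpi+o(1))$. Every eigenvalue of this form has the asymptotic expansion $z_kh^{2/3}+h\cE(z_kh^{2/3},h^{1/2})$.
\end{proposition}

\begin{proof}
Let $u$ be as in Lemma \ref{lem.loc}, with $\lambda=z_kh^{2/3}+h\mathfrak e(h)$ and $\mathfrak e(h)\to\mathfrak e$. The operators $\sA$ and $\sH$ commute and are self-adjoint, and $\mu$ lies on a non-real ray. Therefore
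\[\begin{split}
\|(\sA-z_k)u^\flat\|+|\mu|\|\sH u^\flat\|&\le C\|(\sA-z_k+\mu\sH)u^\flat\|\\
&\le C|\mu|+C|\mu|^{5/4}\|(\sA+\sH)u^\flat\|.
\end{split}\]
It follows that $(\sA+\sH)u^\flat$ is bounded, that $(\sA-z_k)u^\flat\to0$, and that $\sQ u^\flat=o(\mu)$. By compactness, a subsequence of $u^\flat$ converges to a unit vector $\fa_k\otimes\phi$. Projecting the equation on $\fa_k$ and dividing by $\mu$ gives $\sH\phi=\mathfrak e\phi$.

Consequently, for each small $\delta>0$, the resolvent of $\sL_h^\varphi$ is $\sO(1/|h|)$ on the circle $|\lambda-z_kh^{2/3}-h\varpi|=\delta|h|$. If there were no eigenvalue inside, the same bound would hold inside by the maximum principle. This contradicts Proposition \ref{prop.quasi}, and the first claim follows.

Now let $u$ be a normalized eigenfunction for such an eigenvalue $\lambda$. Every limit of $u^\flat$ is a unimodular multiple of $\fa_k\otimes\phi_0$. So $|\int u\psi J|\ge c>0$, where $\psi$ is the quasimode of Proposition \ref{prop.quasi}. The operator $\sL^\varphi_h$ is symmetric for this bilinear form, and hence $h^{-2/3}\lambda-\ell=\sO(|\mu|^N)$.
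\end{proof}

\section{Irreducibility of the spectral curve}\label{sec.irr}
We first show that no component of $\cZ$ can carry only finitely many of the $E_j$. We then show that $E_j$ and $E_{j+1}$ lie on the same component for all large $j$, because they nearly cross at the second threshold.

\subsection{Simple eigenvalues}
The first lemma is a version of the von Neumann--Wigner rule; compare \cite{Tey}.

\begin{lemma}\label{lem.simple}
For almost every $a$, all the eigenvalues of $H_F$ on $\Omega_a$ are simple for all real $F$.
\end{lemma}

\begin{proof}
Consider a triple $(a,F,E)$ for which $E$ has multiplicity $m\ge2$, with real orthonormal eigenfunctions $u_p$. Pull the operator back to $\Omega_0$. Near this triple, the Lyapunov--Schmidt reduction gives a real symmetric $m\times m$ matrix $M(a,F,E)$, smooth in $(q_a,F,E)$, whose kernel has the dimension of $\ker(H_F-E)$. By Hadamard's formula, the derivative of $M_{pp'}$ in a direction $\dot q$ is
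\[-\int_{\partial\Omega_a}\dot q\,\nu_x\,\partial_\nu u_p\,\partial_\nu u_{p'}\,\dd S.\]
Here $\nu$ is the outward normal, $\nu_x$ is its first component, and $\dot q$ is transported to $\partial\Omega_a$.

The derivatives of $M_{11}$, $M_{12}$ and $M_{22}$ are linearly independent. Indeed, the monomials in \eqref{eq.family} span a dense subspace of $L^2(\partial\Omega_0)$, and $\nu_x\ne0$ near $A_0$. A linear relation would thus make a non-zero quadratic form in the analytic functions $\partial_\nu u_1,\partial_\nu u_2$ vanish near $A_0$. One of its complex linear factors would then vanish there, contradicting Holmgren's theorem.

So the equations $M_{11}=M_{12}=M_{22}=0$, which hold wherever the multiplicity is $m$, can be solved locally for three of the coordinates of $a$. When the other coordinates are fixed, the solutions form a smooth image of a piece of the $(F,E)$-plane, which is a null set in $\R^3$. Fubini's theorem and a countable covering, for each $m$, finish the proof.
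\end{proof}

Assume that the conclusion of Lemma \ref{lem.simple} holds for $\Omega$. Then $\cZ$ is smooth along each curve $\Gamma_j=\{(F,E_j(F)):F\in\R\}$. So $\Gamma_j$ lies in one irreducible component and meets no other. The next proof uses the scarcity argument from the theory of analytic multifunctions \cite{Aup}.

\begin{lemma}\label{lem.infinite}
Under this assumption, every irreducible component $\mathcal X$ of $\cZ$ contains infinitely many of the curves $\Gamma_j$.
\end{lemma}

\begin{proof}
On $\cZ$ we have $\Re E\ge-C|F|$ and $|\Im E|\le C|\Im F|$. Fix $F_0$, and take $R$ such that no point of $\mathcal X$ above $F_0$ has $\Re E=R$. For $F$ near $F_0$, the points of $\mathcal X$ above $F$ with $\Re E<R$ are then the roots of a monic polynomial with holomorphic coefficients and no repeated factor. We count them with multiplicity.

Let $\psi_l(F)$ be minus the sum of the $l$ smallest real parts of the points above $F$, and $-\infty$ if there are fewer than $l$ points. By the local description, $\psi_l$ is upper semicontinuous, and it is subharmonic near each point where it is finite. Hence it is subharmonic on $\C$ or identically $-\infty$.

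Suppose that $\mathcal X$ contains exactly $m<\infty$ curves $\Gamma_j$. Then $\psi_{m+1}=-\infty$ on $\R$, which is not polar, so $\psi_{m+1}\equiv-\infty$. Thus every fiber has at most $m$ points, and $m\ge1$. Outside the closed polar set $\{\psi_m=-\infty\}$, the fiber has exactly $m$ points, and their sum $s(F)$ is holomorphic. Since $|\Im s|\le C|\Im F|$, the function $\Im s$ extends harmonically to $\C$ and is linear. So $s$ is affine. But \eqref{eq.three} gives $s(F)=mz_1F^{2/3}(1+o(1))$ as $F\to+\infty$, a contradiction.
\end{proof}

\subsection{The spectrum near the second threshold}
Now $\mu>0$, and $\Lambda_j(\mu)=\mu^4E_j(\mu^{-6})$ are the eigenvalues of $h^{-2/3}\sL_h$. We fix
\[N_0=2n+3,\qquad N=6n+22,\qquad M\ge1+z_2/\min_i\omega_i.\]
Let $\ell_*(\mu)=z_2+\mu\varpi+\sO(\mu^3)$ and $\psi_*$ be given by Proposition \ref{prop.quasi} with $k=2$. The next result is a Birkhoff normal form in the spirit of \cite{Sj,CVN}.

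\begin{proposition}\label{prop.nf}
Assume that the $\omega_i$ are linearly independent over $\Q$. There is a real polynomial $\rho$ such that, with
\[\ell_\alpha(\mu)=z_1+\mu\varpi+2\mu\,\omega\cdot\alpha+\mu^2\rho(\mu\alpha,\mu),\]
the following holds for small $\mu$.
\begin{enumerate}[\rm i.]
\item The numbers $\ell_*$ and $\ell_\alpha$, for $\mu|\alpha|\le M$, are within $C\mu^N$ of $\{\Lambda_j\}_{j\ge1}$.
\item If $\mu^{N-n-1}\le\delta\le\mu^2$, then
\[\#\{j:|\Lambda_j-\ell_*|\le\delta\}\le1+\#\{\alpha:\mu|\alpha|\le M,\ |\ell_\alpha-\ell_*|<2\delta\}.\]
\end{enumerate}
For fixed $(f_\beta)$, the coefficients of $\rho$ and $\ell_*$ are smooth in $\omega$ outside finitely many hyperplanes.
\end{proposition}

\begin{proof}
Let $\fW$ be the algebra generated by $\mu$, $Y=\mu^{1/2}\sigma$ and $\Xi=\mu^{1/2}D_\sigma$. It contains $\mu\sH$, and its commutators lie in $\mu\fW$. Let $\sF_M=\operatorname{span}\{\phi_\alpha:\mu|\alpha|\le M\}$. Using creation and annihilation operators, we write each $p\in\fW$ as a finite sum of terms $p^\gamma\in\fW$, $\gamma\in\Z^n$, that map $\phi_\alpha$ to a multiple of $\phi_{\alpha+\gamma}$. They are bounded on $\sF_M$ uniformly in $\mu$, and
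\begin{equation}\label{eq.hom}
[\mu\sH,p^\gamma]=2\mu(\omega\cdot\gamma)p^\gamma.
\end{equation}
The term $p^0$ multiplies $\phi_\alpha$ by a polynomial in $(\mu\alpha,\mu)$.

\emph{Formal construction.} By Taylor's formula,
\[\sP=\sA+(\Xi-(\nabla f)(\mu Y)D_\tau)^2+\mu^{-2}f(\mu Y)\sim\sA+\mu\sH+\sum_{m\ge1}\mu^mP_m,\]
where $P_m\in\fW+\fW D_\tau+\fW D_\tau^2$. We solve
\[\sP U=UP_{\rm eff},\qquad U=\fa_1+\sum_{m\ge1}\mu^mU_m,\qquad P_{\rm eff}=z_1+\mu\sH+\sum_{m\ge1}\mu^mp_m.\]
Here $p_m\in\fW$, and $U_m$ is a finite sum of elements of $\fW$ multiplied by Schwartz functions of $\tau$ that vanish at $0$. At order $m$ the equation is $(\sA-z_1)U_m=\fa_1p_m+{}$known terms. We choose $p_m$ so that the right-hand side is orthogonal to $\fa_1$, and solve for $U_m$. Since $\langle D_\tau\fa_1,\fa_1\rangle=0$, we get $p_1=\sum_{|\beta|=3}f_\beta Y^\beta$.

As $p_1^0=0$, formula \eqref{eq.hom} gives a skew-symmetric $B\in\fW$ with $[\mu\sH,B]=-\mu p_1$. An $l$-fold commutator with $B$ lies in $\mu^l\fW$. So $e^{-B}P_{\rm eff}e^B$ is a formal series equal to $z_1+\mu\sH$ modulo $\mu^2$. For $m=2,\dots,N$, conjugation by $\exp(\mu^{m-1}B_m)$ with a suitable $B_m\in\fW$ removes the terms of order $\mu^m$ with $\gamma\ne0$. After truncation we have $V\in1+\mu\fW$ and a diagonal $p\in\fW$ such that
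\[P_{\rm eff}\,e^BV=e^BV(z_1+\mu\sH+\mu^2p)\quad\text{modulo }\mu^N.\]
We define $\rho$ by $p\phi_\alpha=\rho(\mu\alpha,\mu)\phi_\alpha$. Only finitely many divisors $\omega\cdot\gamma$ have been used.

\emph{Quasimodes.} Let $\hat B$ be the compression of $B$ to $\sF_{M+3}$. It is skew-adjoint and uniformly bounded. For $|s|\le1$ and $M'\le M+1$, the unitary operator $e^{s\hat B}$ maps $\sF_{M'}$ into $\sF_{M'+1/2}$ up to $\sO(\mu^\infty)$, because the first $c/\mu$ terms of its series do so. On $\sF_{M+2}$, any fixed iterated commutator of compressions agrees with the true one. Taylor's formula in $s$ therefore shows that the last identity holds on $\sF_M$, with $\hat B$ in place of $B$, up to $\sO(\mu^N)$.

Truncate $U$, and let $\psi_\alpha$ be $Ue^{\hat B}V\phi_\alpha$ multiplied by a fixed cutoff near $A_0$. All powers of $Y$ and $\Xi$ are bounded on $\sF_{M+3}$, so the cutoff and the Taylor remainders are harmless. We obtain
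\[\|(\sP-\ell_\alpha)\psi_\alpha\|=\sO(\mu^N),\qquad\sum c_\alpha\psi_\alpha=\fa_1\otimes e^{\hat B}\sum c_\alpha\phi_\alpha+\sO(\mu)\|c\|_{\ell^2}.\]
By self-adjointness we may replace $\rho$ by its real part. This proves i. It also shows that the Gram matrix of $(\psi_*,\psi_\alpha)$ is $1+o(1)$ in operator norm.

\emph{Counting.} Let $u$ be a unit vector in the spectral subspace of the interval $[\ell_*-\delta,\ell_*+\delta]$. Lemma \ref{lem.loc} applies to $u$. Since $\sQ$ is symmetric, \eqref{eq.Q} gives by duality
\[\|(\sA+\sH)^{-1}(\sA+\mu\sH-\ell_*)u^\flat\|=o(\mu).\]
For an eigenvalue $\mathfrak e$ of $\sH$, we have $|z_l+\mu\mathfrak e-\ell_*|\ge c\mu(z_l+\mathfrak e)$, unless $l=1$ and $\mu\mathfrak e\le2z_2$, or $l=2$ and $\mathfrak e=\varpi$. So $u$ is within $o(1)$ of $\fa_1\otimes\sF_{M-1}+\C\,\fa_2\otimes\phi_0$. It is therefore within $o(1)$ of the span of $\psi_*$ and the $\psi_\alpha$, and
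\[|\langle u,\psi_*\rangle|^2+\sum_\alpha|\langle u,\psi_\alpha\rangle|^2=1+o(1).\]
If $|\ell_\alpha-\ell_*|\ge2\delta$, then $\langle u,\psi_\alpha\rangle=\sO(\mu^N/\delta)$. There are $\sO(\mu^{-n})$ such terms, so their sum is $o(1)$. Thus the remaining scalar products define an injective map on the spectral subspace, which proves ii.
\end{proof}

For $\mu|\alpha|$ bounded we have
\begin{equation}\label{eq.slope}
\ell_\alpha-\ell_*=z_1-z_2+2\mu\,\omega\cdot\alpha+\sO(\mu^2),\qquad\partial_\mu(\ell_\alpha-\ell_*)=2\omega\cdot\alpha+\sO(\mu).
\end{equation}
So $\ell_\alpha$ crosses $\ell_*$ transversally. For most $\omega$, these crossings occur one at a time.

\begin{lemma}\label{lem.dioph}
Fix $(f_\beta)$. For almost every $\omega$ and all sufficiently small $\mu$, at most one $\alpha$ with $\mu|\alpha|\le M$ satisfies $|\ell_\alpha-\ell_*|<2\mu^{N_0}$.
\end{lemma}

\begin{proof}
Let $\omega$ vary in a small closed cube that avoids the exceptional hyperplanes. For large $|\alpha|$, the function $\ell_\alpha-\ell_*$ has a unique zero $\mu_\alpha$ with $\mu_\alpha|\alpha|\le M$. It satisfies $\mu_\alpha\asymp1/|\alpha|$ and $\nabla_\omega\mu_\alpha=\sO(\mu_\alpha)$. For $\alpha'\ne\alpha$ with $|\alpha'|\le C|\alpha|$, the function
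\[d(\omega)=\mu_\alpha^{-1}(\ell_\alpha-\ell_{\alpha'})(\mu_\alpha)\]
has gradient $2(\alpha-\alpha')+\sO(\mu_\alpha^2|\alpha-\alpha'|)$. So the set $\{|d|\le|\alpha|^{-2n-1}\}$ has measure $\sO(|\alpha|^{-2n-1})$. These measures are summable over $\alpha$ and $\alpha'$. By the Borel--Cantelli lemma, for almost every $\omega$ and all but finitely many pairs,
\[|\ell_\alpha-\ell_{\alpha'}|(\mu_\alpha)\ge c\mu_\alpha^{2n+2}.\]
Suppose that $\alpha\ne\alpha'$ both satisfy the inequality of the lemma. By \eqref{eq.slope}, $|\alpha|$ and $|\alpha'|$ are of order $1/\mu$, and $\mu-\mu_\alpha=\sO(\mu^{N_0+1})$. Hence $(\ell_\alpha-\ell_{\alpha'})(\mu_\alpha)=\sO(\mu^{N_0})$, which is impossible for small $\mu$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.irr}}
The boundary of $\Omega_a$ near $0$ is the graph of
\begin{equation}\label{eq.fa}
f(y)=f^0(y)+q_a(f^0(y),y),
\end{equation}
where $f^0$ is the graph function of $\Omega_0$. The coordinate $a_{0,\beta}$ affects only the coefficient of $y^\beta$. By Fubini's theorem, for almost every $a$, Proposition \ref{prop.nf} applies and the conclusions of Lemmas \ref{lem.simple} and \ref{lem.dioph} hold. Fix such an $a$. By Lemma \ref{lem.infinite}, it suffices to show that $\Gamma_j$ and $\Gamma_{j+1}$ lie in the same component for all large $j$.

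Fix a small $\mu_0$. By Proposition \ref{prop.nf} i, the closed sets $\{\Lambda_j\ge\ell_*-C\mu^N\}$ and $\{\Lambda_{j+1}\le\ell_*+C\mu^N\}$ cover $(0,\mu_0]$. The first contains $\mu_0$ if $j$ is large. The second contains all small $\mu$, by \eqref{eq.three}. So they meet at a point $\mu_j$, where
\[\Lambda_j,\Lambda_{j+1}=\ell_*+\sO(\mu_j^N).\]
Since $\Lambda_j\to\infty$ locally uniformly in $\mu>0$, we have $\mu_j\to0$.

Let $\delta=\mu_j^{N_0}$. By Proposition \ref{prop.nf} ii and Lemma \ref{lem.dioph}, no other eigenvalue is within $\delta$ of $\ell_*$ at $\mu_j$. By Proposition \ref{prop.nf} ii with $\mu_j\delta$ in place of $\delta$, some $\ell_\alpha$ is within $2\mu_j\delta$ of $\ell_*$. By Proposition \ref{prop.nf} i, it follows that $(\ell_\alpha-\ell_*)(\mu_j)=\sO(\mu_j^N)$.

Let $r=\mu_j^{N_0+4}$. For complex $\mu$ with $|\mu-\mu_j|\le r$, the operator $\mu_j^4H_{\mu^{-6}}$ differs from its value at $\mu_j$ by $\sO(\mu_j\delta)$ in norm. So it has exactly two eigenvalues within $\delta/2$ of $\ell_*(\mu_j)$, and none at distance $\delta/2$.

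Suppose that $\Gamma_j$ and $\Gamma_{j+1}$ lie in different components. Then each of the two components accounts for one of these eigenvalues. Hence the gap $D=\Lambda_{j+1}-\Lambda_j$ extends holomorphically to the disc $|\mu-\mu_j|\le r$, with $|D|\le1$. It is positive on the real diameter. With $s=r^3$, Cauchy's estimate for $D''$ gives
\[D(\mu_j+s)\le D(\mu_j+s)+D(\mu_j-s)\le2D(\mu_j)+Cs^2r^{-2}\le C(\mu_j^N+r^4).\]
On the other hand, at $\mu_j+s$ both $\ell_*$ and $\ell_\alpha$ are within $C\mu_j^N$ of $\{\Lambda_j,\Lambda_{j+1}\}$. By \eqref{eq.slope} they differ by at least $s-C\mu_j^N$. Thus $r^3\le C(\mu_j^N+r^4)$. Since $r^3=\mu_j^{N-1}$, this is false for large $j$.\qed

\section{Proof of the main theorem}\label{sec.main}
Theorem \ref{thm.main} follows from the previous sections and the next proposition, which is purely algebraic.

\begin{proposition}\label{prop.recover}
Assume that the numbers $\omega_i$ and $f_\beta$, $|\beta|\ge3$, are algebraically independent over $\Q$. If $\tilde f$ has the same series $\cE(T,\epsilon)$ as $f$, then the Taylor series of $\tilde f$ and $f$ agree after a permutation and reflections of the coordinates $y_i$.
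\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By \eqref{eq.fa} and Theorem \ref{thm.irr}, for almost every $a$ the hypothesis of Proposition \ref{prop.recover} holds and $\cZ$ is irreducible. Let $\widetilde\Omega$ satisfy Assumption \ref{ass} and have the same Stark curve as $\Omega_a$. By \eqref{eq.three}, the two domains have the same $x_{\min}$ and the same $\varpi$. The spectral curve $\widetilde\cZ$ contains $\Gamma_1$, so it contains all of $\cZ$.

Hence the eigenvalue of $\sL_h$ given by Proposition \ref{prop.complex} is also an eigenvalue of $\widetilde\sL_h$. Applying the same proposition to both domains gives
\[\cE(z_kh^{2/3},h^{1/2})=\tilde\cE(z_kh^{2/3},h^{1/2})\quad\text{for all }k\ge1.\]
The coefficient of each power of $h$ is a polynomial in $z_k$, and there are infinitely many $z_k$. So $\cE=\tilde\cE$, and Proposition \ref{prop.recover} applies.
\end{proof}

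It remains to prove Proposition \ref{prop.recover}. We shall sum the series $\cE_w(T)$. This amounts to a Gaussian beam construction \cite{BB} along the orbit that bounces on the boundary at $A_0$ with energy $T$. The sums have poles at the resonances of this orbit.

\subsection{Summation with respect to $T$}
Let $T=t^2$ with $t>0$ small, and define $\vartheta_i\in(0,\pi/2)$ by
\begin{equation}\label{eq.theta}
\sin\vartheta_i=2\omega_it.
\end{equation}
The differential equation in \eqref{eq.b} has the formal solutions
\[B_\pm(S)=\exp\Big(\pm\ii tS+\sum_{r\ge1}\epsilon^{2r}b_r^\pm(S)\Big),\qquad b_r^\pm(0)=0.\]
The Riccati equation for $B_\pm'/B_\pm$ shows that $b^\pm_r\in\Q[\ii,t^{-1}][S]$ has degree at most $r+1$. The series $b$ is a constant multiple of $B_+-B_-$. So \eqref{eq.bc} says that the functions $u_\pm=B_\pm(X-\cE+K)v$ agree on $X=g(\sigma)$.

We look for $v$ with Fourier transform
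\[\hat v(\xi)=\exp\Big(-\sum_i\frac{\cos\vartheta_i}{2\omega_i}\xi_i^2+\sum_{w\ge1}\epsilon^wQ_w(\xi)\Big),\qquad\deg Q_w\le w+2.\]
Then $u_\pm$ is an integral in $\xi$ whose exponent is $\epsilon^{-2}$ times a formal series in $\epsilon$, $\epsilon^2X$, $\epsilon\sigma$ and $\epsilon\xi$. By the formal stationary phase expansion, the coefficient of $\epsilon^w$ in $\log u_\pm(g(\sigma),\sigma)$ is a polynomial in $\sigma$ of degree at most $w+2$. Its terms of degree $w+2$ come from the critical value of the exponent.

At $\epsilon=0$ the integrand is a multiple of
\begin{equation}\label{eq.gauss}
\exp\Big(\ii\sigma\cdot\xi-\sum_i\frac{e^{\mp\ii\vartheta_i}}{2\omega_i}\xi_i^2\Big).
\end{equation}
Up to a common factor, the boundary values of $u_\pm$ are then
\[\exp\Big(\mp\ii t\cE_0\pm\frac\ii2\sum_i\vartheta_i-\frac12\sum_i\omega_i\cos\vartheta_i\,\sigma_i^2\Big).\]
They agree if
\begin{equation}\label{eq.E0}
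\cE_0=\frac1{2t}\sum_i\vartheta_i.
\end{equation}

Let $\langle\cdot\rangle$ denote the mean for the Gaussian weight $\exp(-\sum\omega_i\cos\vartheta_i\,\sigma_i^2)$, and let $\mathsf H_\gamma=\sigma^\gamma+\dots$ be its orthogonal Hermite polynomials. Define polynomials $q_\gamma(\xi)$ by
\[\exp\Big(-\ii c\cdot\xi+\sum_i\frac{\omega_ic_i^2}{4\cos\vartheta_i}\Big)=\sum_\gamma\frac{\omega^\gamma c^\gamma}{\gamma!}q_\gamma(\xi).\]
The normalized average of the left-hand side against \eqref{eq.gauss} is
\[\exp\sum_i\Big(\zeta_i\sigma_i-\frac{\zeta_i^2}{4\omega_i\cos\vartheta_i}\Big),\qquad\zeta_i=\omega_ie^{\pm\ii\vartheta_i}c_i.\]
This is the generating function of the $\mathsf H_\gamma$. So the average of $q_\gamma$ is $e^{\pm\ii\gamma\cdot\vartheta}\mathsf H_\gamma$.

Write $Q_w=\sum_{0<|\gamma|\le w+2}c_{w,\gamma}q_\gamma$. At order $\epsilon^w$, the equation $\log u_+=\log u_-$ on the boundary becomes
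\begin{equation}\label{eq.rec}
\sum_\gamma c_{w,\gamma}\sin(\gamma\cdot\vartheta)\mathsf H_\gamma+t\Big(\sum_{|\beta|=w+2}f_\beta\sigma^\beta+R_w(\sigma)-\cE_w\Big)=0.
\end{equation}
Here $R_w$ is a polynomial of degree at most $w+2$. It is determined by the previous steps and by the $f_\gamma$ with $|\gamma|<w+2$, and $R_1=0$. So \eqref{eq.rec} determines $\cE_w$ and the $c_{w,\gamma}$.

These quantities are polynomials in $\cE_0$ and in the $f_\gamma$ with $|\gamma|\le w+2$. Their coefficients are rational functions of $t$ and the $e^{\ii\vartheta_i}$ over $\Q(\ii,\omega)$. The denominators are products of $t$, $e^{\ii\vartheta_i}$, $\cos\vartheta_i$ and $\sin(\gamma\cdot\vartheta)$ with $0<|\gamma|\le w+2$.

Expanding this solution in Laurent series at $t=0$ gives a solution of \eqref{eq.bc} in $\sV((t))[[\epsilon]]$. Up to normalization, its $\epsilon^0$-term is the one of Proposition \ref{prop.formal}. The linear equation for each higher term is uniquely solvable over $\C[[t]]$, modulo normalization, and hence over $\C((t))$. So the functions $\cE_w$ just constructed are the sums of the series $\cE_w(t^2)$.

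By \eqref{eq.E0}, the series $\cE_0$ determines the odd power sums of the $\omega_i$. So, after a permutation, $\tilde\omega=\omega$.

Let $\Sigma$ be the Riemann surface of all complex solutions $(t,\vartheta)$ of \eqref{eq.theta}. It is connected, because the branch points $\pm1/(2\omega_i)$ are distinct. Identities that hold for small $t$ therefore hold on $\Sigma$. Adding $2\pi$ to $\vartheta_1$ changes $\cE_0$ but not $t$ or the $e^{\ii\vartheta_i}$. So these identities remain true when $\cE_0$ is treated as an indeterminate. \emph{From now on we set this indeterminate equal to $0$.}

\subsection{Residues at the resonances}
Let $|\beta|=j\ge3$. A point $P\in\Sigma$ is a \emph{$\beta$-resonance} if, at $P$:
\begin{enumerate}[\rm i.]
\item $t\ne0$ and all $\cos\vartheta_i\ne0$;
\item $\sin(\beta\cdot\vartheta)$ has a simple zero;
\item $\sin(\gamma\cdot\vartheta)\ne0$ for all other $\gamma\in\N^n$ with $0<|\gamma|\le j$.
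\end{enumerate}
At such a point, $t$ and the $e^{\ii\vartheta_i}$ are algebraic over $\Q(\omega)$. We call $\beta$ \emph{even} if all its entries are even. We put $\Theta_\nu=t^{-2}\sin^2(\nu\cdot\vartheta)$, and we denote the unit multi-indices by $\be_i$.

\begin{lemma}\label{lem.exist}
Every $\beta$ with $|\beta|\ge3$ has a resonance. If $|\beta|\ge4$, $\beta$ is not even, $\nu\le\beta$ and $|\nu|=2$, then there are two $\beta$-resonances with different values of $\Theta_\nu$.
\end{lemma}

\begin{proof}
These are algebraic statements about $(\omega,t,e^{\ii\vartheta})$ over $\Q(\ii)$. Any two algebraically independent tuples $\omega$ are related by an automorphism of $\C$ fixing $\ii$. So it suffices to treat one such tuple, which we may choose near any point.

If $\sin(\beta\cdot\vartheta)=\sin(\gamma\cdot\vartheta)=0$ with $\gamma$ not proportional to $\beta$, then $t$ and the $e^{\ii\vartheta_i}$ generate a field of transcendence degree at most $n-1$. For $t\neq0$ this is impossible, by \eqref{eq.theta}. So condition iii only has to be checked for $\gamma$ proportional to $\beta$.

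Take $\omega$ near $(1,\dots,1)$, and solve $\beta\cdot\vartheta=m\pi$ with $t>0$ and $\vartheta_i\in(0,\pi/2)$. The left-hand side has positive derivative in $t$. For $m=1$ we get a resonance. If $j\ge5$ and $\beta$ is not even, $m=2$ gives a second one. For $\nu=\be_p+\be_q$ we have
\[\Theta_\nu=4(\omega_p\cos\vartheta_q+\omega_q\cos\vartheta_p)^2,\]
which is strictly decreasing in $t$. This settles all cases except the second claim for $j=4$.

In that case some $\beta_l$ equals $1$. Since $\Theta_\nu=\Theta_{\beta-\nu}$ at a resonance, we may assume that $\nu_l=0$. Take $\omega_l$ small and the other $\omega_i$ near $1$. The two equations $\sum_{i\ne l}\beta_i\vartheta_i\pm\vartheta_l=\pi$ have simple solutions with different $t$. For the minus sign we replace $\vartheta_l$ by $\pi-\vartheta_l$. This gives two resonances, and the same monotonicity applies.
\end{proof}

Let $p_\beta$ be the coefficient of $\sigma^\beta$ in $R_{j-2}$. It is a polynomial in the $f_\gamma$ with $|\gamma|<j$, and it is holomorphic at every $\beta$-resonance. By \eqref{eq.rec},
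\begin{equation}\label{eq.c}
c_{j-2,\beta}=-\frac{t\,(f_\beta+p_\beta)}{\sin(\beta\cdot\vartheta)}.
\end{equation}

\begin{lemma}\label{lem.res}
At a $\beta$-resonance $P$,
\[\operatorname{Res}_P\big(\cE_{2j-4}\,\dd t\big)=C_P\big(f_\beta+p_\beta(P)\big)^2+r_P.\]
Here $C_P\ne0$ does not depend on the $f_\gamma$, and $r_P$ is a polynomial in the $f_\gamma$ with $|\gamma|<j$. All the coefficients are algebraic over $\Q(\omega)$.
\end{lemma}

\begin{proof}
We first prove a formal Hadamard formula. Denote $\partial/\partial f_\gamma$ by a dot, and let $u_1=b(X-\cE+K)\dot v$. It solves \eqref{eq.pde}. Differentiating \eqref{eq.bc} gives $u_1=(\dot\cE-\dot g)\partial_Xu$ on $X=g$. The vector field
\[\big(u_1\partial_Xu-u\partial_Xu_1,\ \epsilon^2(u_1\nabla_\sigma u-u\nabla_\sigma u_1)\big)\]
has zero divergence. Its flux through $X=0$ vanishes, because $b(K-\cE)$ and $b'(K-\cE)$ are symmetric and commute. So its flux through $X=g$ vanishes too. As $\nabla_\sigma u=-\nabla g\,\partial_Xu$ there, this means that
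\begin{equation}\label{eq.had}
\frac{\partial\cE}{\partial f_\gamma}=\epsilon^{|\gamma|-2}\,\frac{\int\sigma^\gamma\varrho\,\dd\sigma}{\int\varrho\,\dd\sigma},\qquad\varrho=(1+\epsilon^2|\nabla g|^2)(\partial_Xu)^2\big|_{X=g}.
\end{equation}

On the boundary, $\partial_Xu$ is a constant multiple of $u_+\,\partial_X\log(u_+/u_-)$. The last factor is $2\ii t+\sO(\epsilon^2)$, and $Q_w$ enters it only from order $\epsilon^{w+2}$ on. Thus $\varrho$ is a constant multiple of the Gaussian weight times $\exp\sum_{w\ge1}\epsilon^w\varrho_w$. Up to an additive constant, $\varrho_w$ equals $2\sum_{\gamma'} c_{w,\gamma'}e^{\ii\gamma'\cdot\vartheta}\mathsf H_{\gamma'}$ plus a polynomial determined by $f$ and the steps before $w$.

By the definition of a resonance, $c_{j-2,\beta}$ is the only coefficient $c_{w,\gamma'}$ with $w\le j-2$ that can have a pole at $P$. So the coefficient of $\epsilon^w$ in the quotient in \eqref{eq.had} is holomorphic at $P$ for $w<j-2$. For $w=j-2$ it has the same polar part as
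\[2e^{\ii\beta\cdot\vartheta}c_{j-2,\beta}\langle\sigma^\gamma\mathsf H_\beta\rangle.\]
If $|\gamma|=j$, then $\langle\sigma^\gamma\mathsf H_\beta\rangle$ vanishes for $\gamma\ne\beta$ and is non-zero for $\gamma=\beta$. Hence the residue of $\cE_{2j-4}$ does not depend on $f_\gamma$ for $|\gamma|\ge j$, $\gamma\ne\beta$. By \eqref{eq.c}, its derivative with respect to $f_\beta$ is $2C_P(f_\beta+p_\beta(P))$ with $C_P\ne0$.
\end{proof}

To fix the signs hidden in the squares, we need one family of terms of $p_\beta$.

\begin{lemma}\label{lem.quad}
Let $|\beta|\ge4$ with $\beta$ not even, and let $\nu\le\beta$ with $|\nu|=2$. Put $\gamma=\nu+\be_i$ and $\gamma'=\beta-\nu+\be_i$. At a $\beta$-resonance, the coefficient of the monomial $f_\gamma f_{\gamma'}$ in $p_\beta$ is
\[\frac{2\gamma_i\gamma_i'}{\Theta_\nu-4\omega_i^2}.\]
\end{lemma}

\begin{proof}
The monomial has the maximal weight $j-2$, so the terms $b_r^\pm$ do not contribute to it. Put $c_\gamma=c_{|\gamma|-2,\gamma}$ and $C(\sigma)=\sum_\gamma\epsilon^{|\gamma|-2}c_\gamma\sigma^\gamma$. The terms of top degree in $\sum\epsilon^wQ_w$ are $C(\xi_1/\ii\omega_1,\dots,\xi_n/\ii\omega_n)$. The critical point of \eqref{eq.gauss} is $\xi_l=\ii\omega_l\sigma_l^\pm$, where $\sigma_l^\pm=e^{\pm\ii\vartheta_l}\sigma_l$. The perturbation changes the critical value by
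\[C(\sigma^\pm)-\sum_l\frac{e^{\pm\ii\vartheta_l}}{2\omega_l}\big((\partial_lC)(\sigma^\pm)\big)^2+\sO(C^3).\]
Take the difference of the two signs and divide by $2\ii t$. Since $\gamma\ne\gamma'$, the product $c_\gamma c_{\gamma'}$ appears in $p_\beta$ with the factor $-\gamma_i\gamma'_i\sin(\vartheta_i+\beta\cdot\vartheta)/(\omega_it)$. By \eqref{eq.c}, the required coefficient is
\[-\frac{\gamma_i\gamma_i'\,t\,\sin(\vartheta_i+\beta\cdot\vartheta)}{\omega_i\sin(\gamma\cdot\vartheta)\sin(\gamma'\cdot\vartheta)}.\]
If $\beta\cdot\vartheta=m\pi$, the sine in the numerator is $(-1)^m2\omega_it$. The product of the sines in the denominator is $(-1)^mt^2(4\omega_i^2-\Theta_\nu)$.
\end{proof}

\subsection{Recovery of the Taylor series}
We now prove Proposition \ref{prop.recover}. We already know that $\tilde\omega=\omega$. The residues in Lemma \ref{lem.res} are the same for $f$ and $\tilde f$. Let $\mathbb K_j$ be the algebraic closure of the field generated by $\omega$ and the $f_\gamma$ with $|\gamma|<j$. By hypothesis, the $f_\beta$ with $|\beta|=j$ are algebraically independent over $\mathbb K_j$.

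\emph{Cubic terms.} For $|\beta|=3$ we have $p_\beta=0$, so $\tilde f_\beta=s_\beta f_\beta$ with $s_\beta=\pm1$. After reflecting coordinates in $\tilde f$, we may assume that $s_{3\be_p}=1$ for all $p$.

Let $p\ne q$, $\beta=3\be_p+\be_q$ and $\nu=2\be_p$. Take the two resonances of Lemma \ref{lem.exist}. Let $\pi_1,\pi_2\in\mathbb K_4$ be the values of $p_\beta$ there, and let $\tilde\pi_1,\tilde\pi_2\in\mathbb K_4$ be the values for $\tilde f$. By Lemma \ref{lem.quad}, the polynomial $\pi_1-\pi_2$ contains each of the monomials $f_{2\be_p+\be_i}f_{\be_p+\be_q+\be_i}$, $1\le i\le n$. In particular $\pi_1\ne\pi_2$. By Lemma \ref{lem.res},
\[(\tilde f_\beta+\tilde\pi_r)^2-(f_\beta+\pi_r)^2\in\mathbb K_4,\qquad r=1,2.\]
Subtraction gives $(\tilde\pi_1-\tilde\pi_2)\tilde f_\beta-(\pi_1-\pi_2)f_\beta\in\mathbb K_4$. Since $f_\beta$ is transcendental over $\mathbb K_4$, we have $\tilde\pi_1\ne\tilde\pi_2$, and $\tilde f_\beta$ is an affine function of $f_\beta$ over $\mathbb K_4$. Substituting back shows that its slope is $\pm1$. Thus $\tilde\pi_1-\tilde\pi_2=\pm(\pi_1-\pi_2)$.

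By algebraic independence, this is an identity between polynomials in the cubic coefficients. Hence the sign
\[s_{2\be_p+\be_i}\,s_{\be_p+\be_q+\be_i}\]
does not depend on $i$. Comparing $i=p$ with $i=q$ gives $s_{\be_p+2\be_q}=1$ for all $p\ne q$. The common sign is therefore $1$, and any third index $i$ gives $s_{\be_p+\be_q+\be_i}=1$. So $f$ and $\tilde f$ have the same cubic terms.

\emph{Higher terms.} Let $j\ge4$, and suppose that $\tilde f_\gamma=f_\gamma$ for $|\gamma|<j$. For $|\beta|=j$ put $\delta_\beta=\tilde f_\beta-f_\beta$. At every $\beta$-resonance $P$, Lemma \ref{lem.res} gives
\[\delta_\beta\big(\delta_\beta+2f_\beta+2p_\beta(P)\big)=0.\]
If $\beta$ is not even, then $p_\beta$ takes two different values at resonances, by Lemmas \ref{lem.exist} and \ref{lem.quad} and algebraic independence. Hence $\delta_\beta=0$.

If $\beta$ is even, one resonance shows that either $\delta_\beta=0$ or $\delta_\beta\in-2f_\beta+\mathbb K_j$. Moreover, the equality $\cE_{0,j-2}=\tilde\cE_{0,j-2}$ and first-order perturbation theory give
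\[\sum_{\beta\text{ even},\ |\beta|=j}\delta_\beta\int\sigma^\beta\phi_0^2\,\dd\sigma=0.\]
The integrals are non-zero elements of $\Q(\omega)$. If some $\delta_\beta$ were non-zero, this would be a non-trivial affine relation over $\mathbb K_j$ between the $f_\beta$ with $|\beta|=j$. So all the $\delta_\beta$ vanish, and the induction is complete.\qed

\end{document}
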